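\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{cor*}{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{pf}{Proof}
\numberwithin{equation}{section}
\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\E{{\mathcal E}}
\def\F{{\mathcal F}}
\def\N{{\mathcal N}}
\def\X{{\mathcal X}}
\def\EE{{\mathsf E}}
\def\p{\partial}
\def\ii{\sqrt{-1}}
\def\eps{\varepsilon}
\def\rad{{\rm rad}}
\def\Hb{\overline{H}}

\begin{document}
\title[Analytic continuation of Frobenius manifolds]{On the Analytic Continuation of Semisimple Frobenius Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
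\begin{abstract}
We show that every semisimple solution of the WDVV equations which is an entire function is a sum of potentials of finite Coxeter groups or a sum of trigonometric polynomials with positive degrees. We also show that a semisimple solution in at least three variables with an indecomposable Stokes matrix has infinitely many branches, unless this matrix comes from reflections in a finite Coxeter group. This applies to the primitive forms of all isolated hypersurface singularities other than the simple and the simple elliptic ones.
\end{abstract}
\maketitle

\section{Introduction}

Frobenius manifolds first appeared in K.~Saito's theory of primitive forms \cite{sai} and were axiomatized by Dubrovin \cite{d:1}. Both singularity theory and Gromov--Witten theory produce only a germ of the Frobenius potential, and it is a basic problem to understand its analytic continuation (cf. \cite{d:1,mm}).

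The orbifold projective lines $\PP^1_A$, $A=(a_1,a_2,a_3)$, illustrate the problem. Put $\chi_A:=1/a_1+1/a_2+1/a_3-1$. If $\chi_A>0$, the potential is an entire function, and it lives on the orbit space of an extended affine Weyl group \cite{dz,ros,st}. If $\chi_A=0$, it is given by quasi-modular forms \cite{mr,sat}. If $\chi_A<0$, Shiraishi and Takahashi \cite{st} identified the germ with the one for a cusp singularity, and one would like to know whether it also extends to a single-valued function. More generally, Dubrovin \cite[Introduction]{d:1} proposed that potentials with good analytic properties are governed by discrete groups generated by reflections. We shall prove two theorems of this kind, with no assumption on the degrees of the coordinates, on the growth of the potential or on the entries of the Stokes matrix.

In the first part of this paper, we shall study the number of branches. We say that a Stokes matrix $S$ is {\it of Coxeter type} if its braid group orbit is finite and $S+S^T$ is the Gram matrix of a family of roots, possibly linearly dependent, of a finite Coxeter group.

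\begin{thm*}[Theorem \ref{thm:A}]
Let $\F$ be a semisimple Frobenius potential of rank $n\ge3$ whose Stokes matrix is indecomposable and not of Coxeter type. Then $\F$ has infinitely many branches over every point of a non-empty open set in the space of flat coordinates.
\end{thm*}

In the second part, we shall prove a Liouville theorem for the WDVV equations:

\begin{thm*}[Theorem \ref{thm:B}]
A semisimple Frobenius potential which is an entire function is a sum, in independent variables, of potentials of the following two kinds$:$
\begin{enumerate}
\item the polynomial potential of an irreducible finite Coxeter group$;$
\item a potential of dimension one of the form
\[
{\rm const}\cdot t_1^2t_n+f(t_1,\dots,t_{n-1},e^{t_n}),
\]
where $f$ is a polynomial and $t_1,\dots,t_{n-1},e^{t_n}$ have positive degrees.
\end{enumerate}
In particular, its dimension is at most one.
\end{thm*}

Semisimplicity cannot be dropped, since $\frac12t_1^2t_4+t_1t_2t_3+f(t_2)$ is a Frobenius potential for every $f$. The class (ii) is the one singled out by Dubrovin and Zhang \cite{dz}, who constructed its members from extended affine Weyl groups. We do not discuss whether their examples exhaust this class. Nor do we claim a converse of the first theorem.

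As consequences, we obtain the following:

\begin{cor*}[Corollary \ref{cor:sing}]
The potential of a primitive form of an isolated hypersurface singularity has infinitely many branches unless the singularity is simple or simple elliptic. In particular, so does the Gromov--Witten potential of $\PP^1_A$ for $\chi_A<0$.
\end{cor*}

\begin{cor*}[Corollary \ref{cor:gw}]
Let $X$ be a smooth projective variety with $\dim X\ge2$ whose genus zero potential is convergent and semisimple. Then this potential is not entire. It has infinitely many branches if $\dim X$ is even or $c_1(X)^2\ne0$ in $H^4(X,\QQ)$.
\end{cor*}

The closest earlier result is Hertling's theorem \cite[Theorem 5.25]{her} that a semisimple polynomial potential with positive degrees is a sum of potentials of finite Coxeter groups. We use it in the last step. Polynomial and trigonometric potentials of rank at most three were listed in \cite[Appendix A]{d:1}. Singularities of the potential of $\PP^2$ are studied in \cite{guz,gtx}. Finite braid group orbits were studied in \cite{dm,mic,ste}. They describe finite branching in the {\it canonical} coordinates, whereas our hypotheses concern the {\it flat} coordinates, which are in general transcendental functions of the canonical ones.

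Our main tool is the collision of two canonical coordinates. Its asymptotics go back to Jimbo \cite{jim}, and spiral paths were used for the sixth Painlev\'e equation by Guzzetti \cite{guz}. We show that along such spirals infinitely many sheets accumulate over one open set. For entire potentials we then compare the given Riemann--Hilbert problem with one which is solved on a Galois covering of the line, in the manner of Dubrovin \cite{d:1} and Shramchenko \cite{shr} for Hurwitz spaces. The comparison produces entire functions without zeros, to which we apply Borel's theorem.

\section{Notations and Terminologies}\label{sec:2}

We refer to \cite[Lectures 3 and 4]{d:2} and \cite{mal} for the standard facts recalled in this section.

\subsection{Frobenius potentials}
Let $T$ be a complex vector space of dimension $n$ with a non-degenerate symmetric bilinear form $\eta$.

\begin{defn}
A {\it Frobenius potential} of rank $n$ and dimension $d$ is a germ $\F$ of a holomorphic function on $T$, taken modulo polynomials of degree at most two, with the following properties. The product defined by $\eta(a\circ a',a'')=\p_a\p_{a'}\p_{a''}\F$ is associative with a constant unit $e$, and an affine vector field $E$ is given with ${\rm Lie}_E(\circ)=\circ$ and ${\rm Lie}_E\eta=(2-d)\eta$. It is {\it semisimple} if the product is semisimple at a generic point. A {\it branch} of $\F$ over $t\in T$ is a germ at $t$ obtained from $\F$ by analytic continuation.
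\end{defn}

From now on $\F$ is semisimple. The operator $\mu:=1-d/2-\nabla E$ is skew-symmetric and $\mu e=-(d/2)e$. The eigenvalues $u_1,\dots,u_n$ of $E\circ$ are generically distinct. Wherever they are distinct, they are local coordinates and the $\p_i:=\p/\p u_i$ are the idempotents. Fix such a point $t^0$. Denote by $\eps_i$ the standard basis of $\CC^n$ and put $\EE_i:=\eps_i\eps_i^T$ and $U:=\sum u_i\EE_i$. Let $\Psi:T\to\CC^n$ be the isometry sending $\p_i$ to a multiple of $\eps_i$, and put $h=(h_i):=\Psi e$.

\subsection{Stokes matrices}
Let $H$ be the space of $T$-valued solutions of
\begin{equation}\label{eq:conn}
\p_a\xi=z\,a\circ\xi\quad(a\in T),\qquad \p_z\xi=E\circ\xi+z^{-1}\mu\xi
\end{equation}
for $t$ near $t^0$ and $z$ in the universal covering of $\CC\backslash\{0\}$. Write the evaluation map $H\to T$ as $\Theta(t,z)\Xi(z)$, where $\Theta(t^0,z)=1$. Then $\Theta=1+z\Theta_1+\cdots$ is entire in $z$, and
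\begin{equation}\label{eq:t}
\p_a\Theta_1=a\circ,\qquad t=t^0+\Theta_1e.
\end{equation}
Define an automorphism $c$ and bilinear forms $L$, $I$ on $H$ by
\begin{gather*}
\Xi(e^{2\pi\ii}z)=-\Xi(z)c,\qquad L(a,a'):=\eta\big(\Xi(e^{\pi\ii}z)a,\Xi(z)a'\big),\\
I(a,a'):=L(a,a')+L(a',a).
\end{gather*}
We have $L(a',a)=-L(a,ca')$. Hence $c$ preserves $L$, and the radical $\rad$ of $I$ is $\ker(c-1)$. The matrix $Y:=\Psi\Theta\Xi$ satisfies
\begin{equation}\label{eq:Y}
\p_zY=(U+z^{-1}V)Y,\qquad \p_iY=(z\EE_i+V_i)Y,
\end{equation}
where $V=[\gamma,U]$, $V_i=[\gamma,\EE_i]$ and $\gamma_{ij}=\gamma_{ji}=\p_jh_i/h_j$ for $i\ne j$. In particular,
\begin{equation}\label{eq:dt}
\p_i\Psi=V_i\Psi,\qquad \p_i\Theta=z\Psi^{-1}\EE_i\Psi\Theta,\qquad \p_it=\Psi^{-1}\EE_ih.
\end{equation}

Put $\Pi:=\{|\arg z|\le\pi/2\}$ and $\Pi':=e^{\pi\ii}\Pi$. If ${\rm Im}\,u_1<\dots<{\rm Im}\,u_n$, there is a unique basis $\delta=(\delta_1,\dots,\delta_n)$ of $H$ with $Y\delta=(1+O(1/z))e^{zU}$ on $\Pi$. The corresponding basis $\delta'$ for $\Pi'$ is given by $L(\delta'_i,\delta_j)=1$ for $i=j$ and $0$ otherwise. The {\it Stokes matrix} $S:=(L(\delta_i,\delta_j))$ is upper unitriangular, $\delta=\delta'S^T$, and
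\[
c=-S^{-1}S^T=r_1\cdots r_n,\qquad r_i(a):=a-I(a,\delta_i)\delta_i .
\]

The generator $\sigma_i$ of the braid group $B_n$ replaces $(\delta_i,\delta_{i+1})$ by $(r_i\delta_{i+1},\delta_i)$. We call the bases obtained from $\delta$ by braids and changes of signs {\it distinguished}. The full twist sends $\delta$ to $-c\delta$. Any subfamily of a distinguished basis is the initial part of another one. The {\it components} of $S$ are those of the graph with an edge $\{i,j\}$ whenever $S_{ij}\ne0$. Their spans in $H$ do not depend on the distinguished basis. We call $S$ {\it indecomposable} if there is only one component.

\subsection{The Riemann--Hilbert problem}
When $u$ moves, $\delta$ changes by the action of $B_n$. Thus the pairs $p=(u,\delta)$, with $\delta$ distinguished and taken up to signs, form a connected covering $\X$ of the space of unordered configurations of $n$ points in $\CC$. The flow $u\mapsto\rho u$ lifts to a flow $p\mapsto\rho p$ with time $\log\rho$. The bases at $e^{\pi\ii}p$ and $e^{2\pi\ii}p$ are $\delta'$, in reverse order, and $-c^{-1}\delta$.

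Consider multivalued $H^*$-valued functions $f(z)$ with $f(e^{2\pi\ii}z)=-f(z)c$. We write $f(a)$ for the function $f(z)(a)$, and $f(\delta)$ for the row vector $(f(\delta_i))$. The pairing
\[
\langle f,f'\rangle(z):=\sum_if(z)(\delta_i)\cdot f'(e^{\pi\ii}z)(\delta_i')
\]
is single-valued and independent of $\delta$.

\begin{defn}
A {\it lattice} is a free $\CC\{z\}$-module $\Lambda$ of rank $n$ of germs of such functions at $z=0$ which is stable under $z\p_z$. Its {\it exponents} are the eigenvalues of $z\p_z$ on $\Lambda/z\Lambda$. It is {\it admissible} if its exponents have sum zero and $\langle\Lambda,\Lambda\rangle\subset\CC\{z\}$.
\end{defn}

The rows of $\Xi$ generate an admissible lattice $\Lambda_\F$, whose exponents are the eigenvalues of $\mu$. For $p=(u,\delta)$ and a lattice $\Lambda$, let $\E_p(\Lambda)$ be the sheaf on $\PP^1$ of those $f$ which belong to $\Lambda$ near $0$ and for which $f(\delta)e^{-zU}$ and $f(\delta')e^{-zU}$ are bounded near $\infty$ on $\Pi$ and $\Pi'$, respectively. These two vectors have a common limit $f(\infty)$. The sheaves $\E_p(\Lambda)$ are vector bundles which depend holomorphically on the gluing data, and they form a holomorphic family over $\X$. If $\Lambda$ is admissible, they have degree zero, and the pairing is holomorphic on $\PP^1$ with the value $f(\infty)f'(\infty)^T$ at $\infty$.

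The bundle $\E_p(\Lambda_\F)$ is trivial outside a hypersurface $\N\subset\X$, which may be empty. For $p\notin\N$, the global frame $Y$ with $Y(\infty)=1$ factors as $\Psi\Theta\Xi$ with $\Theta(0)=1$. This and \eqref{eq:t} continue $\Psi$, $\Theta$, $h$ and $t$ meromorphically to $\X$, the rows of $\Psi$ being defined up to order and signs. Every point of $\X\backslash\N$ with $h_1\cdots h_n\ne0$ gives a branch of $\F$ over $t(p)$.

\begin{lem}\label{lem:split}
Let $H=H'\oplus H''$ be given by a partition of the set of components. If $\Lambda_\F$ decomposes accordingly, then $\F$ is a sum of two potentials in independent variables. If the graph with the edges $\{i,j\}$, $\gamma_{ij}\not\equiv0$, is disconnected, then $S$ is decomposable.
\end{lem}
\begin{pf}
In the first case $\E_p(\Lambda_\F)$ decomposes, so $Y$ and $V$ are block diagonal, and the assertion follows from \eqref{eq:dt}. In the second case the system \eqref{eq:Y} decomposes.
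\qed
\end{pf}

\begin{defn}
We say that $S$ is {\it of Coxeter type} if its $B_n$-orbit is finite, $S+S^T$ is real and positive semidefinite, and $r_1,\dots,r_n$ generate a finite group $W$ on $\Hb:=H/\rad$.
\end{defn}

\begin{thm}\label{thm:A}
Assume that $n\ge3$ and that $S$ is indecomposable and not of Coxeter type. Then $\F$ has infinitely many branches over every point of a non-empty open subset of $T$.
\end{thm}

\section{Collisions of canonical coordinates}\label{sec:3}

In this section, we shall construct a limit of $\E_p(\Lambda)$ as $u_2-u_1\to0$ and give a criterion for its triviality. Fix a distinguished basis $\delta$ and put
\[
s:=S_{12},\quad b_k:=(S_{1k},S_{2k})^T,\quad Q_k:=S_{1k}^2+S_{2k}^2-sS_{1k}S_{2k}\qquad(k\ge3).
\]
Let $S_0$ be the upper left $2\times2$ block of $S$ and put $\widehat S:=S_0\oplus1_{n-2}$. Note that
\begin{equation}\label{eq:Q}
0\ne a\in\CC^2,\quad a^TS_0a=0,\quad a^Tb_k=0\quad\Longrightarrow\quad Q_k=0.
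\end{equation}
We consider $s=\pm2$ only when $I$ is real and semidefinite, and call this case {\it parabolic}. We then choose signs so that $s=2$, and put
\[
\nu:=\delta_1-\delta_2\in\rad,\qquad N_\nu(a):=L(\nu,a)\nu .
\]
We have $N_\nu\delta_k=0$ for $k\ge3$, the map $1+N_\nu$ preserves $L$, and $\sigma_1\delta=(1+N_\nu)\delta$ up to signs.

\subsection{The limit bundle}
Put $u_1=u_0-x/2$ and $u_2=u_0+x/2$. Let $u':=(u_0,u_3,\dots,u_n)$ vary in a small ball $\mathcal B$ on which ${\rm Im}\,u_0<{\rm Im}\,u_3<\dots<{\rm Im}\,u_n$. Let $x$ vary in the universal covering of a small punctured disc, starting from $0<\arg x<\pi$. We write $\p_0:=\p/\p u_0$ and $\EE_0:=\EE_1+\EE_2$.

Write $s=2\sin\pi\theta$ with $|{\rm Re}\,\theta|\le1/2$. Let $\eps_\pm$ be the vectors $\eps_1\pm\ii\eps_2$ in a suitable order, and define a skew-symmetric matrix $v$ by $v\eps_\pm=\pm\theta\eps_\pm$. The system
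\[
\p_\zeta y=\big({\rm diag}(-1/2,1/2)+\zeta^{-1}v\big)y
\]
has the Stokes matrix $S_0$, since the trace of its monodromy is $2\cos2\pi\theta=2-s^2$. Its canonical solution has the form $y=B(\zeta)\zeta^v\zeta^RK$. Here $B^{\pm1}$ is entire of exponential type, $B(0)=1$ and $K$ is constant. We have $R=0$ for $s\ne\pm2$, and $R$ is a non-zero multiple of $\eps_+\eps_+^T$ in the parabolic case. We extend $v$ and $R$ by zero to $\CC^n$ and set
\[
D:={\rm diag}\big(e^{u_0z}y(xz),e^{u_3z},\dots,e^{u_nz}\big).
\]
For $0<\arg x<\pi$, the condition at $\infty$ defining $\E_p(\Lambda)$ reads
\begin{equation}\label{eq:cond}
f(\delta)D^{-1}\ \text{is bounded on }\Pi,\qquad f(\delta')\widehat S^TD^{-1}\ \text{is bounded on }\Pi'.
\end{equation}
The transition matrices on the two imaginary rays are $D\widehat S^{-T}S^TD^{-1}$ and $DS^{-1}\widehat SD^{-1}$. They are block unipotent, so they tend to $1$ exponentially for every small $x$, whatever $\arg x$ is. Hence \eqref{eq:cond} defines a family of bundles holomorphic in $(\log x,u')$. By the identity theorem it computes the continuation along $\X$ of $\Psi$, $\Theta$ and $t$.

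The condition \eqref{eq:cond} does not change if we replace $D$ by $x^{-v}D$. In the basis $\eps_\pm$ we have
\[
x^{-v}B(xz)x^v=\begin{pmatrix}B_{++}(xz)&\alpha^2B_{+-}(xz)/x\\ \beta^2B_{-+}(xz)/x&B_{--}(xz)\end{pmatrix},
\qquad \alpha:=x^{\frac12-\theta},\quad\beta:=x^{\frac12+\theta}.
\]
If $s\ne\pm2$, we put $D^\natural:=x^{-v}D$. Substituting $x=\alpha\beta$, we regard $D^\natural$ as a holomorphic function of two {\it independent} small parameters $\alpha,\beta$.

In the parabolic case, $K^{-1}RK$ is nilpotent and commutes with $S_0^{-1}S_0^T$, so it equals $\kappa_0N_\nu$ for a constant $\kappa_0$. We may assume $B_{+-}'(0)=0$ by changing $K$. Then $D^\natural:=x^{-v}Dx^{-\kappa_0N_\nu}$ is holomorphic at $x=0$. We consider in this case only lattices with $\Lambda N_\nu\subset\Lambda$. For them, $f\mapsto fx^{-\kappa_0N_\nu}$ identifies the bundles defined by $D$ and $D^\natural$.

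\begin{defn}
The {\it limit bundle} $\E^{\lim}_{u'}(\Lambda)$ is the member of the holomorphic family defined by $D^\natural$ at $\alpha=\beta=0$ (at $x=0$ in the parabolic case). It is given by \eqref{eq:cond} with
\[
D^{\lim}:={\rm diag}\big(e^{u_0z}z^vz^RK,e^{u_3z},\dots,e^{u_nz}\big).
\]
\end{defn}

The limit is attained along a path $x\to0$, which for non-real $\theta$ is the spiral $|x^\theta|=1$. Therefore the identity $D(e^{\pi\ii}z)^TD(z)=\widehat S$ also holds for $D^{\lim}$. So the statements in Section \ref{sec:2} on the degree and the pairing hold for the limit bundle.

If $\E^{\lim}_{u'}(\Lambda_\F)$ is trivial, then the normalized frame $Y^\natural=\Psi^\natural\Theta^\natural\Xi$, the vector $h^\natural:=\Psi^\natural e$ and the point $t^\natural:=t^0+\Theta_1^\natural e$ are holomorphic in the parameters near the limit. On $\X$ we have
\begin{equation}\label{eq:nat}
Y=x^vY^\natural\quad(s\ne\pm2),\qquad Y=x^vY^\natural x^{\kappa_0N_\nu}\quad(s=2).
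\end{equation}
In particular, $t=t^\natural$ if $s\ne\pm2$. The equations \eqref{eq:dt} hold in the limit for $i=0,3,\dots,n$. We write $\EE_0h^\natural=h_+\eps_++h_-\eps_-$.

\subsection{Triviality}
\begin{lem}\label{lem:triv}
Let $\Lambda$ be admissible and assume that $\E^{\lim}_{u'}(\Lambda)$ is non-trivial for all $u'\in\mathcal B$. Then $Q_k=0$ for all $k\ge3$. Moreover, $\Lambda$ contains an element $z^\kappa\varphi$ with $0\ne\varphi\in H^*$, where
\begin{enumerate}
\item ${\rm Re}\,\kappa\le-1+|{\rm Re}\,\theta|$ if $s\ne\pm2$,
\item $\kappa\le-3/2$ and $\varphi=L(\,\cdot\,,\nu)$ in the parabolic case.
\end{enumerate}
\end{lem}
\begin{pf}
A non-trivial bundle of degree zero has a non-zero section vanishing at $\infty$. Let $l\ge1$ be the maximal order of vanishing for generic $u'$. On an open subset of $\mathcal B$, choose a holomorphic family of sections $f$ with $f(\delta)=z^{-l}(f_l+O(1/z))D^{\lim}$ and $f_l\ne0$.

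Let $k$ run through $0,3,\dots,n$ and put $\vartheta:=z\p_z-\sum u_k\p_k$. Then $\p_kf$ and $\vartheta f$ are global sections, with the leading terms $z^{1-l}f_l\EE_k$ and $z^{1-l}f_lR$. Their pairings with $f$ are holomorphic on $\PP^1$ and vanish at $\infty$, so they are zero. This gives
\[
f_l\EE_kf_l^T=0,\qquad f_lRf_l^T=0.
\]
Hence $f_l\in\CC\eps_+^T\cup\CC\eps_-^T$ and $f_lR=0$. The sections vanishing to order $l$ form a vector space on which $f\mapsto f_l$ is injective, so this space is a line. It contains $\vartheta f$, $(\p_0-z)f$ and $\p_kf$ for $k\ge3$. Therefore $z\p_zf=(u_0z+\kappa)f$ for some $\kappa$, that is,
\[
f=e^{u_0z}z^\kappa\varphi,\qquad\varphi\in H^*.
\]

Since $e^{(u_0-u_k)z}$ grows exponentially on the ray $\arg z=\pi/2$, we have $\varphi(\delta_k)=\varphi(\delta'_k)=0$ for $k\ge3$. Thus $\varphi=L(\,\cdot\,,a)$ with $a\in\CC\delta_1+\CC\delta_2$. The monodromy of $f$ shows that $a$ is an eigenvector of $c$, so $L(a,\delta_k)=-L(\delta_k,ca)=0$ for $k\ge3$. The equation $\langle f,f\rangle=0$ gives $L(a,a)=0$. By \eqref{eq:Q} all $Q_k$ vanish.

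The estimate (i) follows from $f(\delta)=O(1/z)D^{\lim}$. In the parabolic case $L(a,a)=0$ forces $a\in\CC\nu$. Since $K\nu\in\CC\eps_+$ and $\varphi(\nu)=0$, we have
\begin{equation}\label{eq:par}
e^{u_0z}z^\kappa\varphi(\delta)(D^{\lim})^{-1}={\rm const}\cdot z^{\kappa+\frac12}\eps_+^T,
\end{equation}
so $\kappa=-l-1/2$.
\qed
\end{pf}

\subsection{Non-degeneracy}
Assume that $\E^{\lim}_{u'}(\Lambda_\F)$ is trivial on $\mathcal B$. In this subsection all quantities are taken in the limit. Put $f_e:=\eta(e,\Theta^\natural\Xi\,\cdot\,)=(h^\natural)^TY^\natural$.

\begin{lem}\label{lem:nondeg}
Let $S$ be indecomposable and $s\ne0$. Assume that $Q_k\ne0$ for some $k$, or that we are in the parabolic case and $f_e(\nu)\not\equiv0$. Then $\EE_kh^\natural\not\equiv0$ for $k=0,3,\dots,n$.
\end{lem}
\begin{pf}
Let $H_0$ be the set of $a\in H$ for which $f_e(a)$ vanishes identically in $(z,u')$. It is a proper $c$-invariant subspace. Put $J:=\{k\ge3\mid h^\natural_k\equiv0\}$.

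By \eqref{eq:dt} we have $\p_kf_e=z(h^\natural)^T\EE_kY^\natural$. If $k\in J$, then $f_e(\delta_k)$ is independent of $u_k$, and it is $O(e^{u_kz})$ on $\Pi$ for all $u_k$ in a disc. So $f_e(\delta_k)e^{-u_kz}$ decays exponentially on a closed half plane, and it is zero by the Phragm\'en--Lindel\"of theorem. Thus $\delta_k\in H_0$. In the same way $\EE_0h^\natural\equiv0$ implies $\delta_1,\delta_2\in H_0$. It is therefore enough to show $H_0=0$.

An element of $H_0$ cannot involve $\delta_j$ with $j\ge3$, $j\notin J$, because the term with the largest such $j$ would dominate on the ray $\arg z=-\pi/2$. So $H_0=\ell\oplus\CC^J$ in the basis $\delta$, for a subspace $\ell\subset\CC^2$. The same reasoning applies to the basis $\delta'$. Together with $cH_0=H_0$ it gives
\[
SH_0=S^TH_0=\ell'\oplus\CC^J,\qquad \ell'=S_0\ell=S_0^T\ell .
\]
Consequently, for $k\in J$ and $j\ge3$, $j\notin J$, we have
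\[
S_{jk}=S_{kj}=0,\qquad b_k\in\ell',\qquad b_j^T\ell=0.
\]
If $\ell=\CC^2$, indecomposability gives $H_0=H$, which is impossible. Suppose that $\ell=\CC a$ is a line. Then $S_0^Ta$ is a multiple of $S_0a$, and it differs from $S_0a$ since $s\ne0$. Hence $a^TS_0a=0$ and $a^T\ell'=0$, so $a^Tb_k=0$ for all $k\ge3$. Then all $Q_k$ vanish by \eqref{eq:Q}, and in the parabolic case $\nu\in H_0$. This contradicts the assumption. So $\ell=0$, and indecomposability gives $J=\emptyset$.
\qed
\end{pf}

\section{Proof of Theorem \ref{thm:A}}\label{sec:4}

By an {\it entry} we mean an entry above the diagonal of the Stokes matrix of any distinguished basis. We shall show that an entry outside $2\cos\pi\QQ$ produces infinitely many branches, and that $S$ is of Coxeter type if there is no such entry.

\subsection{Entries outside $[-2,2]$}
\begin{lem}\label{lem:good}
If a component with at least three elements has an entry outside $[-2,2]$, then there is a distinguished basis with $s\notin[-2,2]$ and $Q_3\ne0$.
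\end{lem}
\begin{pf}
We may assume $s\notin[-2,2]$ and $b_3\ne0$. The number
\[
Q_3+s^2=4-\tfrac12\det\big(I(\delta_i,\delta_j)\big)_{i,j\le3}
\]
is invariant under $B_3$. The braid $\sigma_1^2$ acts on $(\delta_1,\delta_2)$ by $-r_1r_2$, whose eigenvalues are off the unit circle. So its powers make $S_{13}$ or $S_{23}$ arbitrarily large. Moving this pair to the front by $B_3$, we make $|s|$ arbitrarily large, and then $Q_3\ne0$.
\qed
\end{pf}

For such a basis $\theta$ is not real, and the limit bundle for $\Lambda_\F$ is generically trivial by Lemma \ref{lem:triv}. For $\beta$ near a small $\beta_0\ne0$ and $j\in\ZZ$, define
\begin{equation}\label{eq:sheets}
\log x_j:=\frac{\log\beta+2\pi\ii j}{1/2+\theta},\qquad \alpha_j(\beta):=x_j/\beta .
\end{equation}
The {\it sheets} $\alpha=\alpha_j(\beta)$ lie in $\X$. Since $\theta$ is not real, $x_j$ and $\alpha_j$ tend to $0$ uniformly as $j$ tends to one of $\pm\infty$.

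\begin{prop}\label{prop:spiral}
Let $n\ge3$ and let $S$ be indecomposable. If some entry is outside $[-2,2]$, then the conclusion of Theorem \ref{thm:A} holds.
\end{prop}
\begin{pf}
Take the basis of Lemma \ref{lem:good}. By Lemma \ref{lem:nondeg} we can choose $u'$ such that, in the limit, $h^\natural_k\ne0$ for $k\ge3$ and $(h_+,h_-)\ne0$. Exchanging the roles of $\alpha$ and $\beta$ if necessary, we assume $h_+\ne0$. Since $(\EE_2-\EE_1)\eps_\pm=-\eps_\mp$, the equations \eqref{eq:dt} and \eqref{eq:nat} give on $\X$
\begin{gather*}
\Psi^\natural\, x\p_xt=-\tfrac12(\beta^2h_+\eps_-+\alpha^2h_-\eps_+),\\
\Psi^\natural\p_0t=h_+\eps_++h_-\eps_-,\qquad \Psi^\natural\p_kt=h_k^\natural\eps_k\quad(k\ge3).
\end{gather*}
On each sheet $x\p_x=(1/2+\theta)\beta\p_\beta$. The maps $t^\natural(\alpha_j(\beta),\beta,u')$ converge uniformly to $t^\natural(0,\beta,u')$. By the formulas above, the Jacobian of the latter map is a non-zero multiple of $\beta h_+^2h_3^\natural\cdots h_n^\natural$. It does not vanish at a small $\beta_0\ne0$. Hence one fixed ball in $T$ is covered biholomorphically by parts of infinitely many sheets. On the $j$-th sheet two eigenvalues of $E\circ$ differ by $x_j\ne0$, and $x_j\to0$. So there are infinitely many different branches over each point of the ball.
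\qed
\end{pf}

\subsection{Entries with irrational angles}
\begin{prop}\label{prop:rec}
If a component with at least three elements has an entry in $[-2,2]\backslash2\cos\pi\QQ$, then the conclusion of Theorem \ref{thm:A} holds.
\end{prop}
\begin{pf}
We may assume that this entry is $s$ and that $b_3\ne0$. Then $-r_1r_2$ is a rotation of infinite order of $\RR\delta_1+\RR\delta_2$. Hence $\sigma_1^{2j}\delta\to\delta$ along a sequence $j\to\infty$, and the Stokes matrices of these bases are pairwise different. Choose $u$ such that $(u,\delta)\notin\N$ and $h_1\cdots h_n\ne0$. The gluing data of $(u,\sigma_1^{2j}\delta)$ converge to those of $(u,\delta)$. So the corresponding maps $t$ converge uniformly near $u$ to a biholomorphic map, and their images contain a fixed ball. Since a branch determines its Stokes matrix up to signs, infinitely many of these branches are different.
\qed
\end{pf}

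\subsection{Entries with rational angles}
\begin{lem}\label{lem:transfer}
Let $\Gamma\subset B_n$ be a subgroup of finite index. If a homomorphism $\chi:\Gamma\to\RR$ vanishes on all elements conjugate in $B_n$ to a power of $\sigma_1$, then it vanishes on all powers of the full twist which lie in $\Gamma$.
\end{lem}
\begin{pf}
The transfer of $\chi$ is a homomorphism $B_n\to\RR$. Its value on $\sigma_1$ is a sum of values of $\chi$ on conjugates of powers of $\sigma_1$. So it is zero, as the $\sigma_i$ are conjugate. On a central element of $B_n$ lying in $\Gamma$, the transfer equals $[B_n:\Gamma]\chi$.
\qed
\end{pf}

The next statement is close to the results of \cite{dm} for $n=3$ and of \cite{mic,ste} in general. We include a short proof.

\begin{prop}\label{prop:cox}
If all entries lie in $2\cos\pi\QQ$, then $S$ is of Coxeter type.
\end{prop}
\begin{pf}
All entries are algebraic integers in the number field generated by the $S_{ij}$, and all their conjugates lie in $[-2,2]$. So there are finitely many entries, and the orbit is finite.

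Suppose that $I$ is not positive semidefinite on the real span of $\delta$. Passing to a subfamily of minimal size of a distinguished basis, we may assume that $I$ is positive semidefinite on the span of every proper subfamily of every distinguished basis. Then $n\ge3$ and $I$ has exactly one negative square. It is non-degenerate, since otherwise $n-1$ of the $\delta_i$ would span $H/\rad$. The product $c=r_1\cdots r_n$ preserves each half of the light cone, so it has a positive eigenvalue with an eigenvector in the closed cone. This eigenvalue is not $1$ since $\rad=0$. Hence it is simple, $c$ being a Lorentz transformation.

Let $\Gamma$ be the stabilizer of $S$. Each element of $\Gamma$ sends $\delta$ to $g\delta$ for an automorphism $g$ of $(H,L)$, which commutes with $c$. The logarithm of the absolute value of the eigenvalue of $g$ on the above eigenline is a homomorphism $\chi:\Gamma\to\RR$. It is non-zero on the full twist. If the braid is conjugate to $\sigma_1^j$, then in some distinguished basis $g^2$ acts as $(-r_1r_2)^j$ on the first two vectors and fixes the others. Its eigenvalues have absolute value one. This contradicts Lemma \ref{lem:transfer}.

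The same argument applies to all Galois conjugates of $S$. Thus the group generated by the $r_i$ preserves a full lattice and a positive definite form on the direct sum of the Galois conjugates of the real space $H/\rad$. So it is finite.
\qed
\end{pf}

Theorem \ref{thm:A} follows from Propositions \ref{prop:spiral}, \ref{prop:rec} and \ref{prop:cox}.

\section{Entire Frobenius potentials}

The purpose of this section is to prove the following:

\begin{thm}\label{thm:B}
Let $\F$ be a semisimple Frobenius potential which is holomorphic on the whole of $T$. Then $\F$ is a sum, in independent variables, of potentials of the following two kinds$:$
\begin{enumerate}
\item the polynomial potential of an irreducible finite Coxeter group$;$
\item a potential ${\rm const}\cdot t_1^2t_n+f(t_1,\dots,t_{n-1},e^{t_n})$ with a polynomial $f$, $d=1$ and
\[
e=\frac{\p}{\p t_1},\qquad E=t_1\frac{\p}{\p t_1}+\sum_{j=2}^{n-1}d_jt_j\frac{\p}{\p t_j}+r\frac{\p}{\p t_n},\qquad 0<d_j<1,\quad r>0.
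\]
\end{enumerate}
\end{thm}

We assume throughout that $\F$ is entire, and we allow $S$ to be decomposable. We shall construct a canonical lattice $\Lambda_0$, show that $\Lambda_\F=\Lambda_0$, and then read off the form of $\F$.

\subsection{The Stokes matrix}
Let $\Delta\subset T$ be the hypersurface on which $E\circ$ has a multiple eigenvalue.

\begin{lem}\label{lem:iso}
The map $t$ is an isomorphism $\X\backslash\N\to T\backslash\Delta$.
\end{lem}
\begin{pf}
The matrix $\Theta(t,z)$ is single-valued on $T$. So $t\mapsto(u,\delta)$ is a well-defined map $T\backslash\Delta\to\X\backslash\N$, and by \eqref{eq:t} it is a right inverse of $p\mapsto t(p)$. By the identity theorem, the eigenvalues of $E\circ$ at $t(p)$ are the $u_i(p)$ for all $p\in\X\backslash\N$. Hence $t(p)\notin\Delta$. The other composition is therefore defined, and it is the identity because it is so on an open set.
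\qed
\end{pf}

\begin{lem}
The matrix $S$ is of Coxeter type.
\end{lem}
\begin{pf}
Consider first a component with at least three elements. If it has an entry outside $[-2,2]$, take the basis of Lemma \ref{lem:good}. The eigenvalues of $E\circ$ at $t^\natural(\alpha,\beta,u')$ are $u_0\pm\alpha\beta/2,u_3,\dots,u_n$ on the sheets \eqref{eq:sheets}. Since the sheets accumulate, this holds for all small $\alpha,\beta$. The eigenvalues are local coordinates on $T\backslash\Delta$, so $t^\natural$ depends only on $(\alpha\beta,u')$. Thus $t$ is invariant under $x\mapsto e^{2\pi\ii}x$, which contradicts Lemma \ref{lem:iso}. By Propositions \ref{prop:rec} and \ref{prop:cox}, the component is of Coxeter type.

Let $H''$ be the span of the components with two elements whose entry is not in $2\cos\pi\QQ$, and suppose $H''\ne0$. On $H''$ the operator $c$ is diagonalizable and no eigenvalue is a root of unity. On the other components all its eigenvalues are roots of unity. Every lattice is stable under the monodromy, so by Lemma \ref{lem:split} we may assume $H=H''$.

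As the monodromy is diagonalizable, \eqref{eq:conn} has a solution $z^{-d/2}(e+z\xi_1+\cdots)$ at $t^0$. It satisfies $(\nabla E)\xi_1=E(t^0)$. Hence $E$ vanishes at $t^0-\xi_1$, and so do all $u_i$. For a component $\{1,2\}$, the function $(u_1-u_2)^2$ is single-valued on $T\backslash\Delta$ and locally bounded, so it is an entire function with a zero. But it has a single-valued logarithm on $\X$, because $\sigma_1$ has infinite order on $(\delta_1,\delta_2)$. This is a contradiction. Now Proposition \ref{prop:cox} applies.
\qed
\end{pf}

\subsection{The canonical lattice}
For $p=(u,\delta)$, put $\ell_i:=u_i-\RR_{\ge0}$. Let $\lambda:C_p\to\PP^1$ be the Galois covering with group $W$, branched only over the $u_i$ and $\infty$, which is trivialized over the region ${\rm Re}\,\lambda\ll0$ and has the monodromy $r_i$ along the loop following $\ell_i$. Put $C_p^\circ:=\lambda^{-1}(\CC)$. The chains $\ell_i\otimes\delta_i$ form a basis of
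\[
H_1(C^\circ_p,\{{\rm Re}\,\lambda\ll0\})\otimes_W\Hb .
\]
When $\ell_j$ passes across $u_i$, the chain $\ell_j\otimes\delta_j$ changes by $-I(\delta_i,\delta_j)\,\ell_i\otimes\delta_i$, which is the rule for $\delta_j$. So this local system on $\X$ is identified with the constant space $H$, and the boundary map is the projection $H\to\Hb$. In particular,
\begin{equation}\label{eq:rad}
H_1(C_p^\circ)\otimes_W\Hb=\rad .
\end{equation}
Denote by $H^{(1)}$ the generalized eigenspace of $c$ for the eigenvalue $1$.

\begin{lem}\label{lem:prym}
We have $H^1(C_p,\Hb)^W=0$ and $\rad=(c-1)H^{(1)}$. The form $L$ vanishes on $\rad$.
\end{lem}
\begin{pf}
The spaces $H^1(C_p,\Hb)^W$ form a polarized variation of real Hodge structures of weight one, which has trivial monodromy by \eqref{eq:rad}. Its period map is a holomorphic map from $T\backslash\Delta$ to a bounded domain, so it is constant.

We now use Rauch's variational argument \cite{rau}. Let $\omega$ be a $W$-equivariant holomorphic $1$-form on $C_p$ with values in $\Hb$. It extends to the nearby curves with constant periods. So its derivative with respect to $u_i$ at fixed $\lambda$ is $d\phi$, for an equivariant meromorphic function $\phi$ with poles only over $u_i$. At such a point write $\lambda-u_i=\zeta^2$ and $\omega=(\omega_0+O(\zeta))d\zeta$. By equivariance $\omega_0$ is a multiple of a root, and $\phi=-\omega_0/(2\zeta)+O(1)$. All residues of $I(\phi,\omega)$ are equal to $-I(\omega_0,\omega_0)/2$, so $\omega_0=0$. Hence $\omega/d\lambda$ is holomorphic on $C_p$ and vanishes over $\infty$. Thus $\omega=0$.

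It follows that \eqref{eq:rad} is spanned by loops around the points over $\infty$, so $\dim\rad\le\dim\Hb^c$. On the other hand, $c-1$ embeds $\Hb^c=H^{(1)}/\rad$ into $\rad$. This proves the second assertion. The third follows since $c$ preserves $L$ and fixes $\rad$.
\qed
\end{pf}

\begin{defn}
Let $\Lambda_0$ be the lattice of all $f$ with $f(z)=O(|z|^{-1/2})$ as $z\to0$.
\end{defn}

On $H^{(1)}$ its elements are $z^{-1/2}\varphi(z)z^{(c-1)/2\pi\ii}$, where $\varphi$ is holomorphic and $\varphi(0)$ vanishes on the Lagrangian subspace $\rad$. On the sum of the other eigenspaces $c$ has finite order, and the exponents lie in $(-1/2,1/2)$. Hence $\Lambda_0$ is admissible, $z\p_z$ is diagonalizable on $\Lambda_0/z\Lambda_0$, and each of the exponents $\pm1/2$ has multiplicity $\dim\rad$.

\begin{prop}\label{prop:can}
The bundle $\E_p(\Lambda_0)$ is trivial for every $p\in\X$. At every collision, $\E^{\lim}_{u'}(\Lambda_0)$ is trivial for generic $u'$.
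\end{prop}
\begin{pf}
By Lemma \ref{lem:prym} we have $H^1(C_p,{\mathcal O}\otimes\Hb)^W=0$. So there is a unique equivariant $\Hb$-valued meromorphic function $\phi_j$ on $C_p$, with poles only over $u_j$, such that $\phi_j=(u_j-\lambda)^{-1/2}\delta_j+O(1)$ along $\ell_j$. For ${\rm Re}\,z>0$ define
\[
Y^0_j(\delta_i):=\frac{z^{1/2}}{2\sqrt\pi}\int_{\ell_i}I(\phi_j,\delta_i)e^{\lambda z}d\lambda ,
\]
where $\ell_i$ is oriented towards $u_i$. Near $u_i$, the function $I(\phi_j,\delta_i)$ is odd in $(u_i-\lambda)^{1/2}$. Tilting the rays slightly, we obtain $Y^0\delta=(1+O(1/z))e^{zU}$ on $\Pi$.

The matrix $Y^0(p,z)$ is holomorphic in $p$ across the walls, because the chains and the $\delta_i$ change by the same rule. It satisfies $Y^0(\rho p,z)=Y^0(p,\rho z)$ for $\rho>0$, and this identity continues it to all values of $\arg z$. The asymptotics at $e^{\pi\ii}p$ give the condition on $\Pi'$. The integrals at $p$ and $e^{2\pi\ii}p$ coincide, which gives the monodromy $-c$. Finally $Y^0=O(|z|^{-1/2})$ at $0$, since $\phi_j$ is bounded over $\infty$. So the rows of $Y^0$ are global sections which are independent at $\infty$, and they trivialize the bundle since its degree is zero.

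The second assertion follows from Lemma \ref{lem:triv}, because $\Lambda_0$ contains no $z^\kappa\varphi$ with ${\rm Re}\,\kappa<-1/2$.
\qed
\end{pf}

\subsection{The absence of poles}
Let $G$ be the group of automorphisms of $(H,L)$ which permute the distinguished bases and act trivially on $\Hb$. They commute with $c$, so they act trivially on $\rad$ by Lemma \ref{lem:prym}. Hence $(g-1)(g'-1)=0$ for $g,g'\in G$. The group $G$ acts freely on $\X$ by $(u,\delta)\mapsto(u,g\delta)$. The covering $\X/G$ of the configuration space is finite, since both the orbit of $S$ and the group $W$ are finite.

Fix an even multiple $m$ of $|W|$. For a real vector $a$ with the component $a^{(1)}\in H^{(1)}$, the relation $L(a,ca)=-L(a,a)$ gives
\begin{equation}\label{eq:sign}
L(a,(c^m-1)a)=-m\,I(a^{(1)},a^{(1)})\le0 .
\end{equation}

If $|s|<2$, the braid $\sigma_1$ has finite order on $\delta$. Let $\X^+$ be the manifold obtained from $\X$ by filling in the divisors along which exactly one such pair collides. Any divisor of collisions contains points of the form considered in Section \ref{sec:3}, since $u_0$ can be moved below the other points. A holomorphic function which is bounded near one point of a connected divisor extends across the whole of it.

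\begin{lem}\label{lem:ext}
The restriction to $T\backslash\Delta$ of a holomorphic function on $\X^+$ extends to an entire function.
\end{lem}
\begin{pf}
Take a small disc transversal to $\Delta$ at a smooth point $t^1$. On this disc the $u_i$ are Puiseux series. So a power of the boundary loop is a product of positive powers of the full twists of nested or disjoint clusters $J$. The maximal clusters consist of the eigenvalues which coincide at $t^1$. We choose a distinguished basis in which all clusters are intervals.

Let $H_J$ be the span of the $\delta_j$, $j\in J$, and let $c_J$ be the product of the corresponding reflections on $H_J$. The $m$-th power of the twist of $J$ sends $\delta$ to $(1+N_J)\delta$, where $N_J=c_J^m-1$ on $H_J$ and $N_J\delta_k=0$ for $k\notin J$. The image of $N_J$ lies in $\rad\cap H_J$. This space is orthogonal for $L$ to $\delta_k$, $k\notin J$, by triangularity. So $1+N_J\in G$.

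The loop is closed in $\X$ by Lemma \ref{lem:iso}. Hence a linear combination of the $N_J$ with positive coefficients vanishes. By \eqref{eq:sign} for the spaces $H_J$, the form $I$ vanishes on the generalized $1$-eigenspace of each $c_J$. This eigenspace is therefore contained in $\rad$. Since $L$ is non-degenerate on it, it is zero by Lemma \ref{lem:prym}.

So $I$ is positive definite on each $H_J$, and the braids of the maximal clusters produce only finitely many bases. Thus a punctured neighborhood of $t^1$ lies in a {\it finite} covering, contained in $\X$, of the complement of the discriminant in a neighborhood of $u(t^1)$ in $\CC^n/\mathfrak S_n$. All collisions in this covering have $|s|<2$. The elementary symmetric functions of the values of our function on its fibers extend across the smooth part of the discriminant, and then everywhere. Hence the function is bounded near $t^1$, and the lemma follows from Riemann's extension theorems.
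\qed
\end{pf}

Choose $\Lambda':=z^{-l}\Lambda_0\supset\Lambda_\F$ with $l\ge0$. Let $\Gamma_p$ be the space of global sections of $\E_p(\Lambda')$ vanishing at $\infty$. By Proposition \ref{prop:can}, the map $\Gamma_p\to\Lambda'/\Lambda_0$ is an isomorphism. The spaces $\Lambda'/\Lambda_0$ and $\Lambda'/\Lambda_\F$ have the same dimension by admissibility. Fixing their bases, we define
\begin{equation}
P(p):=\det\big(\Lambda'/\Lambda_0\simeq\Gamma_p\longrightarrow\Lambda'/\Lambda_\F\big).
\end{equation}
This function is holomorphic on $\X$, and it vanishes exactly on $\N$. The same definition applies to the families of Section \ref{sec:3} and shows that $P$ is holomorphic on $\X^+$.

\begin{prop}\label{prop:P}
The function $P$ has no zeros on $\X^+$. Hence $\X=T\backslash\Delta$, and $t$ is holomorphic on $\X^+$.
\end{prop}
\begin{pf}
By Lemma \ref{lem:ext}, $P$ is an entire function on $T$. For any $t\in T$, consider the elements of $\Lambda'$ of the form $\varphi(z)\Theta(t,z)\Xi(z)$ with $\varphi\in z^{-1}T^*[z^{-1}]$. They form a space which depends holomorphically on $t$, maps isomorphically onto $\Lambda'/\Lambda_\F$, and equals $\Gamma_p$ off $\Delta$. So $1/P$ is also entire. Therefore $P$ has a logarithm on $T$. If $P$ vanished along a hypersurface in $\X^+$, a small loop around it would be a loop in $T\backslash\Delta$ along which $\log P$ is not single-valued. So $P$ has no zeros. In particular the limit bundles for $\Lambda_\F$ with $|s|<2$ are generically trivial, which gives the last assertion.
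\qed
\end{pf}

\subsection{The equality $\Lambda_\F=\Lambda_0$}
We use Borel's theorem \cite[Chapter VII]{lang}: if finitely many entire functions without zeros are linearly dependent, then two of them are proportional. It holds on $T$ by restriction to the lines through a point.

\begin{lem}\label{lem:inv}
For $g\in G$ we have $P\circ g=P$ and $\Lambda_\F g=\Lambda_\F$. The matrix $\widehat g:=\Xi g\Xi^{-1}$ is holomorphic at $z=0$, and if $\widehat g(0)=1$ then
\begin{equation}\label{eq:transl}
\Psi(gp)=\Psi(p),\qquad\Theta_1(gp)=\Theta_1(p)-\widehat g\,'(0).
\end{equation}
\end{lem}
\begin{pf}
The element $g^j=1+j(g-1)$ preserves $\Lambda_0$ and $\Lambda'$, and $\Gamma_{g^jp}=\Gamma_pg^{-j}$. So $P(g^jp)$ is a polynomial in $j$ of bounded degree. The functions $P\circ g^j$ are thus linearly dependent. They are entire without zeros by Lemma \ref{lem:ext} and Proposition \ref{prop:P}. By Borel's theorem two of them are proportional. A polynomial which is proportional to a non-trivial translate of itself is constant, so $P\circ g=P$.

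Each row of $Y(g^jp)$ is obtained from a row of $Y^0(p)g^{-j}$ by subtracting the element of $\Gamma_{g^jp}$ with the same class modulo $\Lambda_\F$. By Cramer's rule and the invariance of $P$, the matrices $Y(g^jp)$ and $\Psi(g^jp)$ are polynomials in $j$ of bounded degree. By Lemma \ref{lem:ext} applied to $t\circ g^{\pm j}$, the map $g^j$ extends to an automorphism of the complex manifold $T$. By \eqref{eq:dt} its Jacobian is
\[
\prod_ih_i(g^jp)\Big/\prod_ih_i(p).
\]
These Jacobians are again entire functions without zeros which are polynomial in $j$. So they are independent of $j$. A product of polynomials is a non-zero constant only if each factor is constant, and hence $h(gp)=h(p)$.

It follows that $V(gp)=V(p)$. Then $Y(gp)g$ and $Y(p)$ solve the same equation \eqref{eq:Y} with the same asymptotics, so they are equal. The rows of $Y(gp)$ and of $Y(p)$ both generate $\Lambda_\F$, so $\Lambda_\F g=\Lambda_\F$. The equality reads $\Psi(gp)\Theta(gp)\widehat g=\Psi(p)\Theta(p)$, which gives the rest.
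\qed
\end{pf}

\begin{lem}\label{lem:nu}
At a parabolic collision we have $\Xi(z)\nu=z^{1/2}(w+O(z))$ with $\mu w=w/2$ and $\eta(w,e)\ne0$. In particular $d=1$. The vectors $\nu$ of all parabolic collisions span $\rad$.
\end{lem}
\begin{pf}
Since $c\nu=\nu$, we can write $\Xi\nu=z^\kappa(w+O(z))$ with $\kappa\in1/2+\ZZ$, $w\ne0$ and $\mu w=\kappa w$. For $g:=1+N_\nu\in G$ we have
\[
\widehat g=1+e^{\pi\ii\kappa}z^{2\kappa}\big(w\,\eta(w,\,\cdot\,)+O(z)\big).
\]
By Lemma \ref{lem:inv} the odd integer $2\kappa$ is positive, and $g$ acts on $T$ as the translation by $-\widehat g\,'(0)e$. Since $g$ acts freely on $\X$, this vector is not zero. So $\kappa=1/2$ and $\eta(w,e)\ne0$. As $\mu$ is skew-symmetric, $\mu e=-e/2$.

Suppose that the vectors $\nu$ do not span $\rad$. Choose a real $a\in H^{(1)}\backslash\rad$ with $L(\nu,a)=0$ for all of them. The braids sending $\delta$ to $g\delta$ with $g\in G$ form a subgroup of finite index, on which $L(a,(g-1)a)$ is a homomorphism to $\RR$. For a conjugate of a power of $\sigma_1$, the element $g$ is either of finite order, hence trivial, or a power of some $1+N_\nu$. So the homomorphism vanishes there. It does not vanish on $c^m$ by \eqref{eq:sign}. This contradicts Lemma \ref{lem:transfer}.
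\qed
\end{pf}

\begin{prop}\label{prop:equal}
We have $\Lambda_\F=\Lambda_0$.
\end{prop}
\begin{pf}
By Lemma \ref{lem:nu}, $z^\kappa L(\,\cdot\,,\nu)$ belongs to $\Lambda_\F$ only if $\kappa\ge-1/2$. So at a parabolic collision the limit bundles for both $\Lambda_\F$ and $\Lambda_0$ are generically trivial by Lemma \ref{lem:triv}. The operator $x^{\kappa_0N_\nu}$ is unipotent on $\Lambda'/\Lambda_0$ and on $\Lambda'/\Lambda_\F$, so $P$ can be computed with $D^\natural$. Thus $P$ and $1/P$ are bounded at the generic points of all collisions. The product of the values of $P$ on the fibers of the finite covering $\X/G$ is therefore an entire function without zeros on $\CC^n/\mathfrak S_n$.

The substitution $z\mapsto\rho z$ maps $\Gamma_p$ onto $\Gamma_{\rho p}$. Hence $P(\rho p)=\rho^{\tau}P(p)$ with
\[
\tau={\rm tr}(z\p_z|\Lambda'/\Lambda_\F)-{\rm tr}(z\p_z|\Lambda'/\Lambda_0)=\frac12\sum_j\big(\mu_j^2-(\mu_j^0)^2\big),
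\]
where $\mu_j$ and $\mu^0_j$ are the exponents of $\Lambda_\F$ and $\Lambda_0$. The last equality holds because a lattice with exponents $\mu_j$ carries the eigenvalues $\mu_j,\mu_j+1,\dots$ of $z\p_z$, and both sums of exponents are zero. Evaluating the above product at $u=0$, we get $\tau=0$. We can number the exponents so that $\mu_j\equiv\mu_j^0$ modulo $\ZZ$. Since $|\mu^0_j|\le1/2$, the equation $\tau=0$ forces $|\mu_j|\le1/2$.

An element $f$ of $\Lambda_\F$ could now fail to be $O(|z|^{-1/2})$ only through a logarithmic term, whose coefficient is a value of $f$ on $\rad$. These values are $O(|z|^{1/2})$ by Lemma \ref{lem:nu}. So $\Lambda_\F\subset\Lambda_0$, and equality holds since the sums of the exponents agree.
\qed
\end{pf}

\subsection{Proof of Theorem \ref{thm:B}}
The lattice $\Lambda_0$ decomposes according to the components of $S$. By Lemma \ref{lem:split} we may therefore assume that $S$ is indecomposable. By Proposition \ref{prop:equal}, $\mu$ is diagonalizable.

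\medskip\noindent
\underline{Case (i) $\rad=0$}

All eigenvalues of $\mu$, including $-d/2$, lie in $(-1/2,1/2)$. So the eigenvalues $1-d/2-\mu_j$ of $\nabla E$ are positive. Taking the zero of $E$ as the origin, we see that $\F$ is a weighted homogeneous polynomial with positive degrees. By Hertling's theorem \cite[Theorem 5.25]{her}, it is the potential of an irreducible finite Coxeter group.

\medskip\noindent
\underline{Case (ii) $\rad\ne0$}

By Lemma \ref{lem:nu} there are parabolic collisions, and $d=1$. For $g\in G$ we have $\Lambda_0(g-1)\subset z\Lambda_0$, so $\widehat g(0)=1$ and \eqref{eq:transl} holds. At a parabolic collision, \eqref{eq:nat} gives
\begin{equation}\label{eq:log}
\Psi=x^v\Psi^\natural,\qquad\Theta_1=\Theta_1^\natural+{\rm const}\cdot\log x\cdot w\,\eta(w,\,\cdot\,).
\end{equation}
By \eqref{eq:par}, $e^{u_0z}z^{-1/2}L(\,\cdot\,,\nu)$ is a global section of the limit bundle, and it is a multiple of $\eps_+^TY^\natural$. Comparing the two at $z=0$, we see that $\Psi^\natural w$ is a non-zero multiple of $\eps_+$ in the limit. Hence $h_-$ is a non-zero multiple of $\eta(w,e)$. Moreover $f_e(\nu)=z^{1/2}(\eta(e,w)+O(z))$. By Lemmas \ref{lem:nu} and \ref{lem:nondeg}, at $x=0$ and for generic $u'$ we have
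\begin{equation}\label{eq:nonzero}
h_-\ne0,\qquad h^\natural_k\ne0\quad(k\ge3).
\end{equation}

First we shall show that $\dim\rad=1$. Let $\mu e'=-e'/2$ and put $\psi:=\Psi e'$. The eigenvalues of $e'\circ$ are $\psi_i/h_i$. They are invariant under $G$ and under $p\mapsto\rho p$. They are locally bounded on $\X^+$ since $t$ is holomorphic there. By \eqref{eq:log} and \eqref{eq:nonzero} they are also bounded at generic parabolic collisions. Their symmetric functions over the fibers of $\X/G$ are thus entire functions on $\CC^n/\mathfrak S_n$ of degree zero. So each $\psi_i/h_i$ is constant. The equations $\p_j\psi_i=\gamma_{ij}\psi_j$ and $\p_jh_i=\gamma_{ij}h_j$ now give $\psi_i/h_i=\psi_j/h_j$ whenever $\gamma_{ij}\not\equiv0$. By Lemma \ref{lem:split} we get $e'\in\CC e$. So the eigenvalues $\pm1/2$ of $\mu$ are simple, and $\dim\rad=1$.

Next we choose the coordinates. Every $g-1$, $g\in G$, is a real multiple of $N_\nu$, so $G$ is a discrete group of translations along a real line in $\CC w$. Take flat coordinates diagonalizing $\mu$ such that $e=\p/\p t_1$, $\p/\p t_n\in\CC w$, the group $G$ is generated by $t_n\mapsto t_n+2\pi\ii$, and
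\[
E=\sum_{j<n}d_jt_j\frac{\p}{\p t_j}+r\frac{\p}{\p t_n},\qquad d_j=\frac12-\mu_j .
\]
Then $d_1=1$ and $0<d_j<1$ for $1<j<n$. Put $q:=e^{t_n}$. By \eqref{eq:log}, at a parabolic collision $t_1,\dots,t_{n-1}$ are holomorphic in $(x,u')$, and $q$ is $x^{k}$ times a holomorphic unit. The integer $k\ne0$ is determined by the translation $1+N_\nu$. Its sign is the same for all collisions, since the vectors $\nu$ are real and so the $N_\nu$ are positive multiples of each other. We choose the sign of $t_n$ so that $k>0$. The product of the values of $q$ on the fibers of $\X/G$ is then a non-constant homogeneous entire function on $\CC^n/\mathfrak S_n$. Hence $r>0$.

Finally, let $R_1$ be the multiple of $w\,\eta(w,\,\cdot\,)$ with $R_1e=\p/\p t_n$. By \eqref{eq:transl}, $\Theta_1-t_nR_1$ is a holomorphic function of $(t_1,\dots,t_{n-1},q)$ for $q\ne0$. By \eqref{eq:log} it is bounded near a generic parabolic collision. At $x=0$, the images under $\Psi^\natural$ of $w$, $\p_0t^\natural$ and $\p_kt^\natural$ are
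\[
{\rm const}\cdot\eps_+,\qquad h_+\eps_++h_-\eps_-,\qquad h^\natural_k\eps_k\quad(k\ge3),
\]
which are independent by \eqref{eq:nonzero}. So the map $(x,u')\mapsto(t_1,\dots,t_{n-1},q)$ is open there. Thus $\Theta_1-t_nR_1$ is bounded near a point of $\{q=0\}$, and it extends holomorphically across this hyperplane.

By \eqref{eq:t} the third derivatives of $\F$ are entire functions of $(t_1,\dots,t_{n-1},q)$. They are weighted homogeneous with positive weights, so they are polynomials. Therefore $\F$ is a polynomial in these variables plus cubic terms divisible by $t_n$. Such a term must have degree $3-d=2$, so it is a multiple of $t_1^2t_n$. This completes the proof of Theorem \ref{thm:B}.
\qed

\section{Primitive forms and Gromov--Witten theory}

In this section, we shall apply the two theorems to the geometric examples.

\subsection{Isolated hypersurface singularities}
\begin{cor}\label{cor:sing}
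Let $\F$ be the Frobenius potential of any primitive form for an isolated hypersurface singularity. If the singularity is neither simple nor simple elliptic, then $\F$ has infinitely many branches over a non-empty open set. The same holds for the genus zero Gromov--Witten potential of $\PP^1_A$ with $\chi_A<0$.
\end{cor}
\begin{pf}
The solutions of \eqref{eq:conn} are given by oscillatory integrals over Lefschetz thimbles. So $S+S^T$ is, up to sign, the intersection matrix of a distinguished basis of vanishing cycles for a stabilization with an odd number of variables. The Coxeter--Dynkin diagram is connected, and the intersection form is semidefinite only for the simple and the simple elliptic singularities \cite{agv}. Hence Theorem \ref{thm:A} applies. For $\chi_A<0$, the Frobenius manifold of $\PP^1_A$ is isomorphic to that of a primitive form for the cusp singularity $x_1^{a_1}+x_2^{a_2}+x_3^{a_3}-q^{-1}x_1x_2x_3$ by \cite[Theorem 4.1]{st}.
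\qed
\end{pf}

\subsection{Smooth projective varieties}
\begin{cor}\label{cor:gw}
Let $X$ be a connected smooth projective variety with $\dim X\ge2$. Assume that its genus zero potential $\F$ on $H^{\rm even}(X,\CC)$ converges near the large radius limit and is semisimple. Then $\F$ does not extend to an entire function. If $\dim X$ is even or $c_1(X)^2\ne0$ in $H^4(X,\QQ)$, then $\F$ has infinitely many branches over a non-empty open set.
\end{cor}
\begin{pf}
The first assertion follows from Theorem \ref{thm:B}, since $d=\dim X$.

We shall check that $S$ is indecomposable. Let $\varpi$ be the projector of $H$ onto the span of a component $J$. Then $Y\varpi Y^{-1}$ is a polynomial in $1/z$ with the constant term $\sum_{i\in J}\EE_i$. So the idempotent $e_J:=\sum_{i\in J}\p_i$ is the coefficient of $z^0$ in $\Theta\Xi\varpi\Xi^{-1}\Theta^{-1}e$. This formula continues $e_J$ along a ray in $H^2(X,\CC)$ going to the large radius limit. Along the ray, each Taylor coefficient of $\Theta$ is a polynomial up to exponentially small terms, and so is $e_J$. The polynomial part of $e_J$ is an idempotent for the cup product, hence $0$ or $1$. Since the rank of the projector $e_J\circ$ is constant and non-zero, $J=\{1,\dots,n\}$.

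The monodromy $-c$ is conjugate to $(-1)^{\dim X}\exp(2\pi\ii\,c_1(X)\cup)$; see \cite[Lecture 2]{d:2}. Suppose that $S$ is of Coxeter type. Then $c$ has finite order on $\Hb$ and is trivial on $\rad$, so $(c^m-1)^2=0$ for some $m\ge1$. This gives $c_1(X)^2=0$. If $\dim X$ is even, then $\rad=0$ and $c=-1$, so $S=S^T=1$, contrary to indecomposability. Since $n\ge3$, the second assertion follows from Theorem \ref{thm:A}.
\qed
\end{pf}

\end{document}
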